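\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ff}{\texttt{f}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\size}{\textsf{size}}
\newcommand{\nae}{\textsc{nae-sat}}

\title{Poisson--Dirichlet cluster weights in random regular NAE-SAT}
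\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Statistical physics predicts that, in the condensation regime of a sparse random constraint satisfaction problem, the relative sizes of the solution clusters follow a Poisson--Dirichlet law. For random regular $k$-\nae\ with large $k$, Nam, Sly and Sohn proved that boundedly many clusters carry most of the solutions, and left the law of their sizes open. We prove the prediction for this model in the whole condensation regime. It holds when clusters are defined by moves of any length $r_n\le n/4$ tending to infinity, and it fails for moves of bounded length. We also find the limiting laws of the number of solutions, of the overlap distribution, and of the local marginals. The proof needs no moment computation beyond the second. Negating one random literal gives an exchangeable pair of instances, and we show that this symmetry and pairwise independence force the cluster sizes to be mixed Poisson.
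\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In a random constraint satisfaction problem (r\textsc{csp}), $n$ variables are tied together by $m=\alpha n$ random constraints. For many such models, physicists predict an interval of densities just below the satisfiability threshold in which a few clusters hold nearly all solutions. They further predict that the fractions held by these clusters remain random in the limit and have a Poisson--Dirichlet distribution \cite{kmrsz}. This paper proves the second prediction for \emph{random regular $k$-\nae}.

In this model each clause has $k$ Boolean literals, and each variable occurs in $d=\alpha k$ clauses. A clause is satisfied unless all its literals take the same value. The instance $G$ is uniformly random (see Section~\ref{sec:model}), and $Z$ is its number of solutions. The following is known for $k\ge k_0$, where $k_0$ is an absolute constant.
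\begin{itemize}
\item Ding, Sly and Sun \cite{dss} located the satisfiability threshold $\alpha_{\textsf{sat}}$.
\item Sly, Sun and Zhang \cite{ssz} located the condensation threshold $\alpha_{\textsf{cond}}$. For $\alpha\in(\alpha_{\textsf{cond}},\alpha_{\textsf{sat}})$ they showed that $n^{-1}\log Z$ tends to the one-step replica symmetry breaking (1\textsc{rsb}) free energy $s^\star$. Its formula involves a parameter $\la=\la^\star(\alpha,k)\in(0,1)$; see \cite[Definition 3.20]{nss1}.
\item Nam, Sly and Sohn \cite{nss1,nss2} showed in the same range that $\log Z-b_n$ is tight, where
\[
b_n:=ns^\star-\frac{\log n}{2\la},
\]
and that with probability at least $1-\eps$, a bounded number of clusters contain a fraction $1-\eps$ of the solutions.
\end{itemize}
The Poisson--Dirichlet law is posed as an open problem in \cite[Section 1.1]{nss1} and again in \cite{ss}.

Join two solutions if their Hamming distance is at most $r$, and call the connected components \emph{$r$-clusters}. The negation $\neg\CC$ of an $r$-cluster $\CC$ is again an $r$-cluster, and we call the two \emph{antipodal}. With high probability they are distinct for all $\CC$ and all $r\le n/4$ (Lemma~\ref{lem:gap}). Choose one $r_n$-cluster from each antipodal pair and list them as $\CC_1,\CC_2,\dots$ by decreasing size, padding with empty sets. Let $\Gamma_1<\Gamma_2<\cdots$ be the points of a unit Poisson process on $(0,\infty)$. The Poisson--Dirichlet distribution $\PD(\la)$ is the law of $\big(\Gamma_i^{-1/\la}/\sum_j\Gamma_j^{-1/\la}\big)_{i\ge1}$.

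\begin{thm}\label{thm1}
Let $k\ge k_0$ and $\alpha\in(\alpha_{\textsf{cond}},\alpha_{\textsf{sat}})$ with $d=\alpha k\in\N$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $r_n\to\infty$ and $r_n\le n/4$, then $(2|\CC_i|/Z)_{i\ge1}$ converges in distribution in $\ell^1$ to $\PD(\la)$.
\item If $r_n=r\ge1$ is constant, then this convergence fails along every subsequence.
\end{enumerate}
\end{thm}

The conjecture as stated in \cite{nss1,ss} is the case $r_n\asymp\log n$. We also determine the absolute sizes.

\begin{thm}\label{thm2}
In the setting of Theorem~\ref{thm1}(a), there is a random variable $W\in(0,\infty)$, independent of $(\Gamma_i)$, such that
\[
\big(e^{-b_n}|\CC_i|\big)_{i\ge1}\longrightarrow\big((W/\Gamma_i)^{1/\la}\big)_{i\ge1}\ \text{ in }\ell^1,
\qquad
e^{-b_n}Z\longrightarrow 2W^{1/\la}\sum_{i\ge1}\Gamma_i^{-1/\la},
\]
in distribution. The variable $W$ is the function \eqref{eq:W} of the limiting numbers of short cycles.
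\end{thm}

\begin{remark}
We may enlarge $k_0$, keeping it absolute. The earlier results that we use are stated in Proposition~\ref{prop:known}, Theorem~\ref{thm:ssc} and Appendix~\ref{app}. Theorem~\ref{thm:ssc} enters only the proof of Theorem~\ref{thm2}, where it shows that the law of $W$ is the same along all subsequences.
\end{remark}

\subsection{One-step replica symmetry breaking}

The overlap of two solutions is $\rho(z^1,z^2):=1-\frac2n|\{v:z^1_v\ne z^2_v\}|$. For independent uniform solutions, $|\rho|$ concentrates on two values $0$ and $p^\star$ \cite{nss1,nss2}. Our last result gives the masses of these two values. It also describes the uniform measure on solutions near a random variable.

\begin{defn}
Let $\T$ be the infinite $(d,k)$-regular factor tree rooted at a variable. A \emph{site} $o$ is a variable of $G$ together with an ordering of the edges at every vertex. It determines a covering map $\T\to G$, and its \emph{root edge} is the first edge at the root. The \emph{view} $\theta_o(x)$ of $x\in\{0,1,\ff\}^V$ assigns to a variable $u$ of $\T$ the value of $x$ at the image of $u$, plus all literals on the path from the root to $u$, modulo $2$. Here $\ff\oplus1=\ff$.
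\end{defn}

Proposition~\ref{prop:local} provides a law $\bT$ on views, which is the local structure of one large cluster. Given $\theta\sim\bT$, fill in its free variables uniformly subject to the clauses, and then negate all variables with probability $1/2$. Let $\Lambda_\theta$ be the law of the result.

\begin{thm}\label{thm3}
Let $k,\alpha$ be as in Theorem~\ref{thm1}, let $(\omega_i)\sim\PD(\la)$, and put $Y:=\sum_i\omega_i^2$, so that $\E Y=1-\la$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item The conditional law of $\rho$ given $G$ converges in distribution to $(1-Y)\delta_0+\frac Y2(\delta_{p^\star}+\delta_{-p^\star})$.
\item Let $z$ be a uniform solution and $o$ a uniform site. The conditional law of $\theta_o(z)$ given $(G,o)$ converges in distribution to $\sum_i\omega_i\Lambda_{\theta_i}$, where the $\theta_i\sim\bT$ are independent of each other and of $(\omega_i)$.
\end{enumerate}
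\end{thm}

Sly and Sohn \cite{ss} found the local limit averaged over the sites, and conjectured a random limit of the form (b).

\subsection{Related works}

The closest works are \cite{nss1,nss2,ss}, and our proof rests on the two-moment analysis of the first two. We know of no earlier proof of the Poisson--Dirichlet law for the clusters of a sparse r\textsc{csp} in the 1\textsc{rsb} class. Below condensation, limit laws for the number of solutions can come from small subgraph conditioning alone \cite{janson}, as in \cite{cw} for regular $k$-\textsc{sat}.

In spin glasses, Poisson--Dirichlet weights are usually derived from the Ghirlanda--Guerra identities, which are enforced by perturbing the Hamiltonian; see \cite{tal}, and \cite{pan} for diluted models. For the pure spherical model, Subag and Zeitouni \cite{sz} proved a Poisson limit by combining two moments with an invariance principle of Liggett \cite{lig}; see also \cite{ra}. We borrow that general strategy. Their invariance is not available here, because a local change of a regular instance creates new clusters. Our substitute, Theorem~\ref{thm:abstract}, is closer in spirit to the Rao--Rubin characterization of the Poisson law by thinning \cite{rr}. Switchings are a classical tool for regular graphs \cite{mw}, and rewiring is used in \cite[Section 6]{nss1} to remove free cycles.

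\subsection{Proof ideas}

Negate one uniformly chosen literal. Depending on its structure near that edge, a cluster may be left unchanged, or may have its size multiplied by $(3/4)^{\pm1}$ or $(7/8)^{\pm1}$. We ignore all other outcomes, including births and deaths. Since the operation is an involution, these five outcomes can be counted from either side. If the outcomes of distinct clusters were jointly independent, the resulting identities would determine all correlation functions of the sizes.

The second moment gives only pairwise independence. Suppose that any $q-1$ clusters are independent. By Bessel's inequality, only boundedly many further clusters are noticeably correlated with a given $(q-1)$-tuple. On the other hand, the negation can rescale such a cluster while fixing the tuple. The mean measure of the logarithmic sizes of these clusters is then finite and translation invariant, so it vanishes.

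The two-moment estimates concern clusters without free cycles. We reduce to that case by a random surgery which destroys all short cycles. The same surgery gives the optimal condition on $r_n$ and the formula for $W$.

\subsection{Organization of the article}

Section~\ref{sec:model} sets up the model and collects the a priori estimates. Section~\ref{sec:cycles} proves pairwise independence for all large clusters. Section~\ref{sec:switch} contains the characterization of mixed Poisson processes and can be read on its own. Theorems~\ref{thm1} and~\ref{thm3} are proved in Section~\ref{sec:pd}, and Theorem~\ref{thm2} in Section~\ref{sec:law}.

\subsection{Notational conventions}

We fix $k,d$ as in Theorem~\ref{thm1} and let $n\to\infty$ with $k\mid nd$. The constants $c,C>0$ do not depend on $n$. We write \emph{whp} for ``with probability tending to one'', and $\|\cdot\|$ for total variation distance.

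\section{The combinatorial model}\label{sec:model}

As in \cite{nss1}, an instance consists of a matching between the $nd$ half-edges at the variables $V$ and the $mk$ half-edges at the clauses, with a literal $L_e\in\{0,1\}$ on each clause half-edge. All instances are equally likely. We name an edge $e$ by its clause half-edge, and write $v(e)$ for its variable. Under $x\in\{0,1,\ff\}^V$, the edge $e$ is \emph{free} if $x_{v(e)}=\ff$. Otherwise it is \emph{frozen} with \emph{value} $x_{v(e)}\oplus L_e$.

The \emph{length} of a cycle is its number of clauses, so a double edge has length one. Its \emph{type} $\zeta$ is its sequence of literals up to rotation and reflection, and $|\zeta|$ denotes the length. We use two standard facts. The numbers $X_\zeta$ of cycles of type $\zeta$ converge to independent Poisson variables with means $\mu_\zeta>0$, and whp no ball of fixed radius contains two cycles.

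\subsection{Frozen configurations and blocks}

\begin{defn}
Let $x\in\{0,1,\ff\}^V$. A clause is \emph{separating} if it has frozen edges of both values. An edge is \emph{forcing} if all edges of its clause are frozen and no other one has its value. We call $x$ a \emph{frozen configuration} if every frozen variable has a forcing edge and every non-separating clause has at least two free edges.

The \emph{free components} of $x$ are the components of the graph on the free variables and non-separating clauses. If all of them are trees, $x$ is \emph{acyclic}. Let $\size(x)$ be the number of solutions extending $x$.
\end{defn}

For a solution $z$, call $F\subset V$ \emph{self-supporting} if each $v\in F$ has an edge that is forcing for $z$ and whose clause has all its variables in $F$. There is a largest such set. The \emph{core} $x[z]$ equals $z$ on this set and $\ff$ elsewhere. It is a frozen configuration, namely the output of the coarsening algorithm of \cite{dss,ssz}. The \emph{block} of $x$ is $B(x):=\{z:x[z]=x\}$. The nonempty blocks partition the solutions.

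\begin{lemma}\label{lem:blocks}
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If two frozen configurations differ on a set $D$, then each variable of $D$ is within distance $2|D|$ of a cycle of length at most $|D|$. If $G$ has no cycle of length at most $r$, then every $r$-cluster lies in one block.
\item $B(x)$ is a product over the free components of $x$, and each factor is determined by its component. The factor of a tree is the set of all its solutions, which is connected under single flips.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be frozen in $x$, with $x'_v\ne x_v$. The clause of a forcing edge of $v$ has a second edge on which $x'$ differs from $x$. Otherwise, under $x'$ it would be non-separating with at most one free edge. The variable of this second edge is frozen in $x$, and its forcing edge is a different edge. Iterating gives a non-backtracking walk through variables of $D$, which proves the first claim.

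The same walk applies when $x=x[z]$ and $x'$ is a solution $z'$ within distance $r$ of $z$. If there is no cycle of length at most $r$, it shows that $z'$ extends $x[z]$. By symmetry $x[z']=x[z]$.

For (b), let $z$ extend $x$. If a free variable of $x$ has a forcing edge for $z$, the clause of that edge is non-separating for $x$. So the condition $x[z]=x$ can be checked in each component separately. If it fails in a component, the walk above for the pair $x[z],x$ stays in that component, which therefore has a cycle. For the connectivity on trees see \cite[Lemma 2.10]{nss1}.
\end{proof}

\subsection{A priori estimates}

Put $w(x):=e^{-b_n}\size(x)$, and $w(S):=e^{-b_n}|S|$ for a set $S$ of solutions. A frozen configuration is \emph{admissible} if it has at most $7n/2^k$ free variables and at most $7nd/2^k$ forcing edges. It is \emph{typical} if, in addition,
\begin{itemize}
\item it has at least $c_0n$ free variables, for a small constant $c_0>0$;
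\item for each $j\ge1$ it has at most $n2^{-kj/4}$ free components with $j$ variables;
\item at most $\log n$ free components contain a cycle, and none contains two.
\end{itemize}
Two configurations are \emph{near-independent} if the fraction of variables where they differ is within $k^22^{-k/2}$ of $1/2$. In this normalization, the known results read as follows.

\begin{prop}\label{prop:known}
All sums below are over admissible frozen configurations.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item \textnormal{(\cite[Proposition 2.2]{dss}, \cite[Lemma 3.3]{ssz})} Whp every core is admissible.
\item \textnormal{(\cite[Corollary 3.6, Theorems 3.21 and 3.22, Proposition 3.23]{nss1})} We have $\E\sum_xw(x)^\la\le C\sqrt n$. Uniformly in $|y|\le n^{1/4}$, we have $\E\sum_xw(x)^\la\one\{e^y\le w(x)<e^{y+1}\}\le C$.
\item \textnormal{(\cite[Proposition 3.5, Lemma 6.3]{nss1})} Atypical configurations contribute $O(n^{-1/2}\log^3n)$ to $\E\sum_xw(x)^\la$.
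\item \textnormal{(\cite[Proposition 4.20, Lemma 4.21]{nss1})} Consider pairs $x^1,x^2$ of typical acyclic configurations that are not near-independent. For fixed $y$, the expected number with both weights in $[e^y,e^{y+1})$ is at most $Ce^{-\la y}+o(1)$. For fixed $t>0$, the expected number with both weights in $[t,1/t]$, and with $x^1$ at Hamming distance more than $M$ from both $x^2$ and $\neg x^2$, is at most $C_t\sum_{j>M}(j+1)^62^{-kj/10}+o(1)$.
\item \textnormal{(\cite[Theorem 1.1]{nss1}, \cite[Theorems 1.1 and 1.4]{nss2})} The variables $\log Z-b_n$ are tight. For two independent uniform solutions, the distance from $|\rho|$ to $\{0,p^\star\}$ tends to zero in probability.
\end{enumerate}
\end{prop}

The factor $(j+1)^6$ in (d) bounds the number of joint empirical distributions on $\{0,1,\ff\}^2$ with one given marginal and $j$ disagreements.

Let $\mm(t):=\sum_x\min(w(x),t)$, summed over admissible $x$. Summing (b) over $y$ and using $0<\la<1$ gives
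\begin{equation}\label{eq:mass}
\E\,\mm(t)\le Ct^{1-\la}\qquad(1/n\le t\le n).
\end{equation}
On the event in (a), every family of disjoint sets $S$ that are unions of blocks satisfies
\begin{equation}\label{eq:mass2}
\sum_S\min(w(S),t)\le\mm(t).
\end{equation}
Call a core \emph{$t$-large} if $w(x)\ge t$. For fixed $t$, the number and the weights of the $t$-large cores are tight, and whp all of them are typical. The remaining blocks have total weight at most $\mm(t)$.

The next lemma is a weak form of \cite[Corollary D.2]{ssz}.

\begin{lemma}\label{lem:gap}
Whp no two solutions have Hamming distance in $[n/10,2n/5]$ or in $[3n/5,9n/10]$.
\end{lemma}

\begin{proof}
By negation it suffices to treat the first interval. Fix two assignments at distance $un$. Their pattern of disagreement on the clause half-edges is an i.i.d.\ Bernoulli$(u)$ sequence conditioned on an event of probability at least $1/(nd+1)$. The expected number of pairs of solutions at this distance is thus at most
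\[
(nd+1)\,2^n\binom n{un}\Big(1-2^{2-k}+2^{1-k}\big(u^k+(1-u)^k\big)\Big)^m .
\]
Since $\alpha\ge(2^{k-1}-2)\log2$ \cite[Proposition 1.4]{ssz}, the exponential rate is at most $H(2/5)-\log2+o_k(1)<0$, where $H$ is the binary entropy.
\end{proof}

We call the $(n/4)$-clusters \emph{states}. Whp every state has diameter less than $n/10$, and every block lies in one state.

\begin{lemma}\label{lem:cyclic}
For fixed $t$, the number of variables in cyclic free components, maximized over the $t$-large cores, is tight.
\end{lemma}

\begin{proof}
There are constants $c,j_0$ such that a typical $x$ has at least $cn$ free trees with at most $j_0$ variables. Each of these has a variable with an edge $e'$ to a separating clause. Suppose that $w(x)\ge t$ and that $x$ has a cyclic component with $j$ variables. Then $1\le n2^{-kj/4}$.

Take an edge $e$ on its cycle, and exchange the variable ends of $e$ and $e'$. In the new instance $x$ is still an admissible frozen configuration. The two components have merged into a tree with between $j+1$ and $j+j_0$ variables, and no other component has changed. The new weight is at least $t2^{-j-j_0}$.

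There are at least $cn$ choices of $e'$. A given outcome arises in at most $Cj^2n2^{-kj/4}$ ways, since both edges end in one free tree of this size. By \eqref{eq:mass}, the expected number of such $x$ is at most $Cj^22^{-kj/4}(t2^{-j-j_0})^{-\la}$, which is summable in $j$. So the size of the largest cyclic component is tight. The number of cyclic components with at most $j$ variables is at most $\sum_{|\zeta|\le j}X_\zeta$, which is also tight.
\end{proof}

\subsection{Local statistics of acyclic configurations}

Let $\theta^R_o$ be the restriction of the view to distance $2R$ from the root. Let $\nu^R[x^1,\dots,x^q]$ be the joint law of the $\theta_o^R(x^i)$ for one uniform site $o$. The following is deduced from the moment analysis of \cite{nss1} in Appendix~\ref{app}. For a single configuration, sharper results are in \cite{ss}.

\begin{prop}\label{prop:local}
There is a law $\bT$ on views, with marginals $\bT^R$, such that for fixed $t,R,\eps$ the following holds whp. Every acyclic $t$-large core satisfies $\|\nu^R[x]-\bT^R\|\le\eps$, and every near-independent pair of such cores satisfies
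\begin{equation}\label{eq:indep}
\|\nu^R[x^1,x^2]-\bT^R\otimes\bT^R\|\le\eps .
\end{equation}
The law $\bT$ is invariant under negation. It is carried by the frozen configurations of $\T$ with finite free components, and it charges every finite pattern occurring in one of them.
\end{prop}

Call an edge \emph{neutral} if the other edges of its clause include two frozen edges of each value. Such a clause is separating and has no forcing edge, whatever variable and literal are placed on the neutral edge. Call a clause \emph{slack} if all its edges are frozen and each value occurs at least twice. For an admissible configuration,
\begin{equation}\label{eq:slack}
\text{all but $14k2^{-k}m$ clauses are slack, and a slack clause has at least $k-2$ neutral edges.}
\end{equation}

\section{Short cycles}\label{sec:cycles}

The goal of this section is to extend Proposition~\ref{prop:local} to all large cores, and to compare states with $r_n$-clusters.

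\subsection{Locally rewired instances}

Fix $\ell\ge0$, and call a cycle \emph{short} if its length is at most $\ell$. Let $A$ be the set of clauses on short cycles, and let $G^-$ be $G$ without these clauses. For each edge $e$ of a clause in $A$, choose an independent uniform edge $e'$, and exchange the variable ends of $e$ and $e'$. Then resample the literals of $A$, and call the result $G^0$. The clauses in $A$ and the clauses of the edges $e'$ are the \emph{modified} clauses. Whp they are distinct, which we assume below.

\begin{lemma}\label{lem:reverse}
Condition on $(X_\zeta)_{|\zeta|\le\ell}$. Up to $o(1)$ in total variation, the surgery can be generated in reverse, as follows. Sample $G^0$ conditioned to have no short cycle. For each required cycle, of length $l$, choose independently and uniformly $l$ clauses, $l$ variables with two edges at each, and $l(k-2)$ further edges. Exchange variable ends between the chosen edges and the edges of the chosen clauses, taken in random order, so that these clauses and variables form the cycle. Give the clauses the required literals on the cycle and uniform literals elsewhere.

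In particular, $\P(G^0\in\cdot)\le C_\ell\,\P(G\in\cdot)+o(1)$.
\end{lemma}

\begin{proof}
List the cycles of each type in random order, with random starting points and directions compatible with their literals. Both procedures then choose their data uniformly. The exchange is an involution. Hence it is a bijection between the two sets of data for which the modified clauses are distinct, $G^0$ has no short cycle, and the short cycles of $G$ are exactly the prescribed ones and are disjoint.

In either procedure these conditions hold whp. Indeed, balls of fixed radius around the randomly chosen places are whp disjoint trees that avoid the short cycles, and no such ball around a short cycle contains a second cycle. The last claim holds because the probability of having no short cycle is bounded below.
\end{proof}

Thus all estimates for $G$ apply to $G^0$, and given $G^0$, each modified clause is uniformly located.

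For $x\in\{0,1,\ff\}^V$, let $\EE(x)$ be the event that every $e'$ is frozen and neutral for $x$ in $G$, and every clause of $A$ is slack for $x$ in $G^0$. By \eqref{eq:slack}, any two admissible configurations satisfy $\P(\EE(x^1)\cap\EE(x^2)\mid G)\ge2^{-(k+1)|A|}$. So if an event $\mathcal B$ and cores $x^1,x^2$ are determined by $G$, then for each $a$,
\begin{equation}\label{eq:transfer}
\P(\mathcal B)\le\P(|A|>a)+2^{(k+1)a}\,\P\big(\mathcal B\cap\EE(x^1)\cap\EE(x^2)\big)+o(1).
\end{equation}
Since $|A|$ is tight, we may assume $\EE(x^1)\cap\EE(x^2)$ when showing that $\mathcal B$ is unlikely.

For a core $x=x[z]$, let $x^-$ be the core of $z$ in $G^-$. It depends only on $x$, on the forcing edges of $x$ and their clauses, and on $A$. Let $D(x)$ be the set of variables in those free components of $x^-$ in $G^-$ that contain a variable of a clause in $A$.

\begin{lemma}\label{lem:surgery}
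Fix $\ell$ and $t$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Outside $D(x)$, the configurations $x$ and $x^-$ agree and have the same free components. None of these contains a short cycle.
\item If $x$ is a $t$-large core and $\EE(x)$ holds, then $x^-$ is a $t$-large core of $G^0$.
\item The maximum of $|D(x)|$ over the $t$-large cores is tight. Whp all free components of $x^-$ in $D(x)$ are trees, for all such $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $F\supset F^-$ be the frozen sets of $x$ and $x^-$, and write $D=D(x)$. Take $v\in F\setminus(F^-\cup D)$, and let $a$ be the clause of a forcing edge of $v$ for $x$. Then $a\notin A$, and $a$ is non-separating for $x^-$. So its variables outside $F^-$ lie in the component of $v$, which avoids $D$. Hence $F^-\cup(F\setminus D)$ is self-supporting in $G^-$, and it equals $F^-$ by maximality. The rest follows, since the components outside $D$ meet no clause of $A$.

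(b) On $\EE(x)$, any solution $z$ of $G$ extending $x$ also solves $G^0$. The modified clauses have no forcing edge for $z$, either in $G^-$ or in $G^0$. So $z$ has the same core in these two instances, and the size of $x^-$ in $G^0$ is at least $\size(x)$.

(c) Let $x$ maximize $|D(x)|$ and assume $\EE(x)$. Only modified clauses differ between $G^-$ and $G^0$. So every variable of $D(x)$ lies in a free component of $x^-$ in $G^0$ that contains a variable of a modified clause. The instance $G^0$ has a tight number of $t$-large cores, all typical whp. For a typical configuration, the free components at the variables of a uniform clause have tight size, and whp they are trees. Lemma~\ref{lem:reverse} and \eqref{eq:transfer} now give tightness.

It follows that whp no clause of an edge $e'$ meets any $D(x)$ in $G$. On $\EE(x)$, the components in $D(x)$ are then themselves free components in $G^0$ at modified clauses. A second use of \eqref{eq:transfer} shows that they are trees.
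\end{proof}

\subsection{Pairs of large clusters}

\begin{prop}\label{prop:pairs}
Fix $t,R,\eps$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Whp every $t$-large core satisfies $\|\nu^R[x]-\bT^R\|\le\eps$, and \eqref{eq:indep} holds for any two $t$-large cores whose states are neither equal nor antipodal.
\item The largest Hamming distance between two $t$-large cores in the same state is tight.
\item With probability tending to one as $n\to\infty$ and then $\ell\to\infty$, the configuration $x^-$ is acyclic for every $t$-large core $x$, and it is the same for all $t$-large cores in one state.
\end{enumerate}
\end{prop}

\begin{proof}
The acyclicity in (c) follows from Lemmas~\ref{lem:cyclic} and~\ref{lem:surgery}. We may assume that $\eps$ is small.

Call a pair of $t$-large cores \emph{$(M,\eps)$-bad} if \eqref{eq:indep} fails and $x^1$ is at distance more than $M$ from both $x^2$ and $\neg x^2$. By Propositions~\ref{prop:known}(d) and~\ref{prop:local}, the probability that an acyclic bad pair exists tends to zero as $n\to\infty$ and then $M\to\infty$.

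Now take any bad pair, fix a large $\ell$, and assume $\EE(x^1)\cap\EE(x^2)$. Outside an event of small probability, $x^{1,-}$ and $x^{2,-}$ are acyclic $t$-large cores of $G^0$. Passing to them changes the law of the views by $o(1)$. So they form an $(M-|D(x^1)|-|D(x^2)|,\eps/2)$-bad pair in $G^0$. By \eqref{eq:transfer}, the probability that any bad pair exists also tends to zero. The statement on single cores transfers in the same way.

If \eqref{eq:indep} holds, then solutions in the two blocks have distance $(1/2+O(2^{-k})+O(\eps))n$, so the states are neither equal nor antipodal. Two cores at bounded distance lie in the same state. This proves (a) and (b).

To finish (c), choose $M$ that bounds the distances in (b) with probability close to one, and let $\ell\ge M$. Let $x^1,x^2$ be in the same state. By Lemma~\ref{lem:blocks}(a), they differ only within distance $2M$ of $A$. By Lemma~\ref{lem:surgery}, $x^{1,-}$ and $x^{2,-}$ then differ only within a tight distance of $A$. In $G^0$, these differences are within a tight distance of the modified clauses.

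On $\EE(x^1)\cap\EE(x^2)$, they are $t$-large cores in one state of $G^0$. Consider all variables at which some such pair of cores of $G^0$ differs. By (b), this set has tight size, and it is determined by $G^0$. By Lemma~\ref{lem:reverse}, its distance to the modified clauses tends to infinity in probability. Hence $x^{1,-}=x^{2,-}$, and \eqref{eq:transfer} completes the proof.
\end{proof}

\begin{cor}\label{cor:merge}
Let $r_n\to\infty$ with $r_n\le n/4$. The ranked weights of the $r_n$-clusters and the ranked weights of the states have $\ell^1$ distance tending to zero in probability.
\end{cor}

\begin{proof}
Fix $t$. By Lemmas~\ref{lem:blocks}(b) and~\ref{lem:cyclic}, whp the block of each $t$-large core lies in one $r_n$-cluster. If $x^{1,-}=x^{2,-}$, then $B(x^1)$ and $B(x^2)$ have the same factors outside $D(x^1)$. They therefore contain solutions at distance at most $|D(x^1)|$, which is tight. By Proposition~\ref{prop:pairs}(c), whp the blocks of all $t$-large cores in a state lie in one $r_n$-cluster. Since $r_n$-clusters refine states, the $\ell^1$ distance is at most $2\mm(t)$. Let $t\to0$ in \eqref{eq:mass}.
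\end{proof}

\section{The switching method}\label{sec:switch}

Let $p$ be a probability measure on a finite set $\MM$ of marks. Let $h,h'>0$ have irrational ratio, and let $\tau:\MM\to\{0,\pm h,\pm h',\dagger\}$. Write $p_u:=p(\tau=u)$, and assume
\[
p_0>1/2,\qquad p_{\pm h}>0,\qquad p_{\pm h'}>0 .
\]
A \emph{system} is a pair $\xi=((y_i)_{i\in I},\nu)$ with the following properties. The set $I\subset\N$ is nonempty, the $y_i$ are real, and $N(y):=|\{i:y_i\ge y\}|$ is finite for every $y$. The measure $\nu$ is a probability on $\MM^I$ under which the coordinates have law $p$ and are pairwise independent. We write $\nu_{i_1\dots i_q}$ for its marginals.

\begin{thm}\label{thm:abstract}
Let $\xi,\xi'$ be random systems with the same law, and let $\theta\in\MM^I$ and $\theta'\in\MM^{I'}$ be random. Assume:
\begin{enumerate}[label=\textnormal{(S\arabic*)}]
\item Given $\xi$, the vector $\theta$ has law $\nu$. Given $\xi'$, the vector $\theta'$ has law $\nu'$.
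\item There is a bijection $\pi$ from $\{i:\tau(\theta_i)\ne\dagger\}$ to $\{i:\tau(\theta'_i)\ne\dagger\}$ with
\[
y'_{\pi(i)}=y_i+\tau(\theta_i),\qquad\tau(\theta'_{\pi(i)})=-\tau(\theta_i),\qquad\nu'_{\pi(i_1)\dots\pi(i_q)}=\nu_{i_1\dots i_q}.
\]
\item $\E N(y)\le Ce^{-\la y}$ for all $y\in\R$.
\end{enumerate}
Then $\nu=p^{\otimes I}$ almost surely. Moreover, there is a random variable $W\in(0,\infty)$ such that, given $W$, the $y_i$ form a Poisson process of intensity $W\la e^{-\la y}dy$.
\end{thm}

\begin{proof}
Let $u\in\{h,h'\}$. Counting the indices with $y_i\ge y$ and $\tau(\theta_i)=u$ on both sides of $\pi$ gives $p_u\E N(y)=p_{-u}\E N(y+u)$. Thus $\E N$ is geometric along the two-sided progression $y+u\mathbb Z$. It is not identically zero, so (S3) forces
\begin{equation}\label{eq:balance}
p_{-u}=e^{\la u}p_u .
\end{equation}

\emph{Step 1: a conserved quantity.} For $j\ge0$ put $Y_j:=e^{-\la jh}N(-jh)$, and define $Y'_j$ likewise. Let
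\[
S_j:=\frac{e^{-\la jh}}{p_{-h}}\big|\{i:y_i\ge-jh,\ \tau(\theta_i)=-h\}\big|
=\frac{e^{-\la(j+1)h}}{p_h}\big|\{i:y'_i\ge-(j+1)h,\ \tau(\theta'_i)=h\}\big| ,
\]
where the equality uses (S2) and \eqref{eq:balance}. By pairwise independence,
\begin{equation}\label{eq:S}
\E[S_j\mid\xi]=Y_j,\qquad\operatorname{Var}(S_j\mid\xi)\le Ce^{-\la jh}Y_j,\qquad S_j\le CY_j .
\end{equation}
The same holds with $(\xi',Y'_{j+1})$ in place of $(\xi,Y_j)$. By (S3), $\E(Y_j-Y'_{j+1})^2\le Ce^{-\la jh}$. Using the marks with $\tau=0$ instead gives $\E(Y_j-Y'_j)^2\le Ce^{-\la jh}$. Hence $Y_j$ and $Y'_j$ converge almost surely to the same finite limit $W$. It is a function of $\xi$, and also a function of $\xi'$.

\emph{Step 2: moments.} Fix $T<\infty$. We claim that $M_q:=\sup_j\E[Y_j^q;W\le T]$ is finite for every integer $q\ge1$. The case $q=1$ is (S3).

For $q\ge2$, let $\Phi(y):=y^q\chi(y/b)$, where $\chi:[0,\infty)\to[0,1]$ is smooth, has compact support and equals one near zero. Then $|\Phi''(y)|\le Cy^{q-2}$ uniformly in $b$. Taylor's formula and \eqref{eq:S} give
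\[
\big|\E[\Phi(S_j)\mid\xi]-\Phi(Y_j)\big|\le Ce^{-\la jh}Y_j^{q-1},
\]
and similarly for $(\xi',Y'_{j+1})$. The event $\{W\le T\}$ is measurable on both sides, so
\[
\big|\E[\Phi(Y_j);W\le T]-\E[\Phi(Y_{j+1});W\le T]\big|\le Ce^{-\la jh}M_{q-1}.
\]
Sum over $j$, and use bounded convergence as $Y_j\to W$. This yields $\E[\Phi(Y_j);W\le T]\le T^q+CM_{q-1}$. Letting $b\to\infty$ proves the claim.

\emph{Step 3: joint independence.} Let $q\ge3$, and suppose that almost surely all marginals of $\nu$ on $q-1$ coordinates equal $p^{\otimes(q-1)}$. Fix $\eps>0$. Call a tuple of distinct indices \emph{dependent} if $|\nu_{i_1\dots i_q}(a)-p^{\otimes q}(a)|>\eps$ for some $a\in\MM^q$.

Fix $i_1,\dots,i_{q-1}$ and $a$. The functions $\one\{\theta_i=a_q\}-p(a_q)$ are orthogonal in $L^2(\nu)$ and have norm at most one. For $i\notin\{i_1,\dots,i_{q-1}\}$, their inner product with $\prod_{l<q}\one\{\theta_{i_l}=a_l\}$ is $\nu_{i_1\dots i_{q-1}i}(a)-p^{\otimes q}(a)$. By Bessel's inequality, at most $|\MM|^q/\eps^2$ indices $i_q$ complete $i_1,\dots,i_{q-1}$ to a dependent tuple.

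Fix $y$ and $T$, and define a measure on pairs consisting of a law on $\MM^q$ and a real number by
\[
Q(\cdot):=\E\Big[\one\{W\le T\}\,\big|\{\text{dependent tuples}:\ y_{i_1},\dots,y_{i_{q-1}}\ge y,\ (\nu_{i_1\dots i_q},y_{i_q})\in\cdot\}\big|\Big].
\]
By the last paragraph and Step 2, $Q$ is finite. For a law $\gamma$ on $\MM^q$, let $g_\pm(\gamma)$ be the $\gamma$-probability that the values of $\tau$ are $(0,\dots,0,\pm h)$. The map $\pi$ sends the dependent tuples with values $(0,\dots,0,h)$ bijectively to those with values $(0,\dots,0,-h)$. By (S1) and (S2), for bounded $F$,
\[
\int F(\gamma,s+h)\,g_+(\gamma)\,Q(d\gamma,ds)=\int F(\gamma,s)\,g_-(\gamma)\,Q(d\gamma,ds).
\]
Taking $F$ independent of $s$ shows that $g_+=g_-$ holds $Q$-almost everywhere. So the finite measure $g_+Q$ is invariant under $s\mapsto s+h$, and is therefore zero.

On the other hand, $\one\{\tau_1=\tau_2=0\}\ge\one\{\tau_1=0\}+\one\{\tau_2=0\}-1$. After multiplying by the indicator of the other $q-2$ conditions, each term on the right involves at most $q-1$ coordinates. Hence
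\[
g_+\ge(2p_0-1)\,p_0^{q-3}\,p_h>0\qquad Q\text{-almost everywhere}.
\]
Thus $Q=0$. Since $\eps,y,T$ are arbitrary, all marginals on $q$ coordinates are products. By induction, $\nu=p^{\otimes I}$.

\emph{Step 4: correlation functions.} Let $\varphi\ge0$ be bounded with compact support. Define a measure $\varrho$ on $\R^q$ by
\[
\int F\,d\varrho:=\E\Big[\varphi(W)\sum_{i_1,\dots,i_q\text{ distinct}}F(y_{i_1},\dots,y_{i_q})\Big].
\]
It is symmetric, and it is locally finite by Step 2. Count the tuples with values $(0,\dots,0,u)$ on both sides of $\pi$. By Step 3 and \eqref{eq:balance},
\[
\int F(s_1,\dots,s_{q-1},s_q+u)\,d\varrho=e^{\la u}\int F\,d\varrho\qquad(u=h,h').
\]
So $e^{\la(s_1+\dots+s_q)}\varrho$ is invariant under a dense group of translations. It follows that $\varrho=a\prod_l\la e^{-\la s_l}ds_l$ for a constant $a$. Evaluate both sides on $[-jh,\infty)^q$ and let $j\to\infty$. Step 2 gives uniform integrability, so $a=\E[\varphi(W)W^q]$.

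Thus, given $W$, the factorial moment measures are those of the stated Poisson process, and they determine its law. Finally, $W>0$ because $I\ne\emptyset$.
\end{proof}

\section{Convergence to the Poisson--Dirichlet distribution}\label{sec:pd}

\subsection{Negating one literal}

Let $o$ be a uniform site with root edge $e$, and let $a$ be the clause of $e$. Let $G'$ be $G$ with $L_e$ negated. Then $(G,G',o)$ and $(G',G,o)$ have the same law. Put $h_j:=-\log(1-2^{-j})$. We define the \emph{effect} $\tau$ of this operation on a configuration $x$ as follows.
\begin{itemize}
\item If $e$ is neutral, then $\tau=0$.
\item Suppose that $a$ has exactly $j\in\{2,3\}$ free edges, and that all other clauses at these $j$ variables are separating. Suppose also that $e$ is frozen, and that the other $k-j-1$ frozen edges of $a$ share one value. Then $\tau=h_j$ if $e$ has this value too, and $\tau=-h_j$ if not.
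\item In all other cases, $\tau=\dagger$.
\end{itemize}
The effect is a function of $\theta_o^2(x)$. Whp the ball of radius five around the root is a tree, which we assume.

\begin{lemma}\label{lem:flip}
If a core $x$ of $G$ has effect $\tau\ne\dagger$, then $x$ is a core of $G'$ with effect $-\tau$ and with the same forcing edges. Both $\size(x)$ and $|B(x)|$ are multiplied by $e^\tau$.
\end{lemma}

\begin{proof}
The clause $a$ has no forcing edge in either instance. If $\tau=0$, the free components do not change. If $\tau=-h_j$, then $j$ isolated free variables are replaced by a tree with one clause and $2^j-1$ solutions. If $\tau=h_j$, the reverse happens. Now apply Lemma~\ref{lem:blocks}(b).
\end{proof}

Fix $R\ge2$, and take $p=\bT^R$, $h=h_2=\log(4/3)$ and $h'=h_3=\log(8/7)$ in Section~\ref{sec:switch}. The ratio $h/h'$ is irrational. The probabilities $p_{\pm h},p_{\pm h'}$ are positive by Proposition~\ref{prop:local}. Since large cores exist, \eqref{eq:slack} and Proposition~\ref{prop:pairs}(a) give $p_0>1/2$.

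In each antipodal pair of states, consider the blocks of greatest cardinality and select the lexicographically first of their cores. List the selected cores as $x^1,x^2,\dots$, in decreasing order of the sizes of their states $K_1,K_2,\dots$. Put
\[
y_i:=\log w(K_i),\qquad\theta_i:=\theta^R_o(x^i),
\]
and let $\nu$ be the law of $(\theta_i)$ given $G$. When the list ends, put $y_i=-\infty$ and use a fixed mark. Define the primed objects from $(G',o)$. Let $\pi(i)$ be the index of $x^i$ in the primed list, or $\infty$ if it does not occur, and define $\pi'$ symmetrically.

All these objects take values in compact metrizable product spaces. So every subsequence has a further subsequence along which they converge jointly in law. In the limit, put $I:=\{i:y_i>-\infty\}$.

\begin{prop}\label{prop:limit}
Every such limit satisfies the hypotheses of Theorem~\ref{thm:abstract}, and $(w(K_i))_{i\ge1}$ converges in law in $\ell^1$ along the subsequence.
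\end{prop}

\begin{proof}
By \eqref{eq:mass2}, whp at most $\mm(t)/t$ states have weight at least $t$, and the other states have total weight at most $\mm(t)$. With \eqref{eq:mass}, this gives (S3) and the convergence in $\ell^1$. Proposition~\ref{prop:known}(e) then gives $I\ne\emptyset$.

The same bound for blocks shows that, for fixed $y$ and small $t$, with probability close to one all $i$ with $y_i\ge y$ have $w(B(x^i))\ge2t$. So Proposition~\ref{prop:pairs}(a) gives the required marginals of $\nu$. Property (S1) holds for each $n$, and it passes to the limit by testing against continuous functions.

For (S2), let $y_i\ge y$ and $\tau(\theta_i)=u\ne\dagger$. The site is independent of $G$. By Proposition~\ref{prop:pairs}(b), whp all $t$-large cores in $K_i$ therefore have the same mark as $x^i$. By Lemma~\ref{lem:flip} they are cores of $G'$, with blocks scaled by $e^u$. They lie in one state $K'$ of $G'$, since their mutual distances are tight.

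The site is also independent of $G'$. So whp all $t$-large cores in $K'$ arise from cores in $K_i$ in this way. Hence $|w(K')-e^uw(K_i)|\le C(\mm(2t)+\mm'(2t))$, and the largest blocks of $K_i$ and $K'$ have the same cores. Thus $K'=K'_{\pi(i)}$ and $\pi'(\pi(i))=i$. The index $\pi(i)$ is tight by \eqref{eq:mass}.

Finally, negating one literal changes the joint law of the views of given configurations by $O(1/n)$. Letting $n\to\infty$ and then $t\to0$ proves (S2).
\end{proof}

\subsection{Proofs of Theorems~\ref{thm1} and~\ref{thm3}}

\begin{proof}[Proof of Theorem~\ref{thm1}(a)]
By Proposition~\ref{prop:limit} and Theorem~\ref{thm:abstract}, every subsequence has a further subsequence along which
\begin{equation}\label{eq:subseq}
(w(K_i))_{i\ge1}\longrightarrow\big((W/\Gamma_i)^{1/\la}\big)_{i\ge1}\quad\text{in law in }\ell^1,
\end{equation}
with $W\in(0,\infty)$ independent of $(\Gamma_i)$. By Corollary~\ref{cor:merge}, the same holds for $(w(\CC_i))$. Normalizing by the sum removes $W$. So all subsequential limits equal $\PD(\la)$.
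\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}(b)]
Take $\ell=r+1$. Condition on $G$ having exactly one short cycle, with variables $u_1,\dots,u_\ell$ in cyclic order, whose $i$th clause has literal $0$ at $u_i$ and literal $1$ at $u_{i+1}$. This event has probability bounded below. Generate $G$ from $G^0$ as in Lemma~\ref{lem:reverse}.

For suitable $t$ and $M$, with probability at least $1/2$ the instance $G^0$ has a block $B(x)$ of weight at least $t$, with at most $M$ variables in cyclic components. By Propositions~\ref{prop:local} and~\ref{prop:pairs}(a), the following then has probability bounded below. The chosen clauses are slack, the chosen edges are neutral, the $u_i$ are isolated free variables, and all other edges of the new cycle clauses are frozen with value $1$.

On this event the cycle clauses say that $z_{u_i}\le z_{u_{i+1}}$ for all $i$. So $B(x)$ gives rise to two blocks of $G$, one with all $u_i$ frozen to $0$ and one with all $u_i$ frozen to $1$. They are isometric and have weight at least $t2^{-\ell}$. By Lemma~\ref{lem:blocks}, each is a union of at most $2^M$ $r$-clusters.

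Since $e^{-b_n}Z$ is tight, there is $\delta>0$ such that, with probability at least $\delta$, two entries of $(2|\CC_i|/Z)$ are equal and at least $\delta$. This is a closed event in $\ell^1$, and it is null under $\PD(\la)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
By Lemma~\ref{lem:gap}, whp $\rho>4/5$ for solutions in the same state, $\rho<-4/5$ for solutions in antipodal states, and $|\rho|<1/5$ otherwise. By Theorem~\ref{thm1}(a), the conditional probabilities of these three cases converge to $(Y/2,Y/2,1-Y)$. Proposition~\ref{prop:known}(e) identifies the three overlaps as $p^\star$, $-p^\star$ and $0$. This proves (a).

For (b), fix a ball in $\T$. Up to an arbitrarily small error, we may keep only finitely many $K_i$, and only the blocks of their $t$-large cores. Whp all these cores in $K_i$ agree with $x^i$ near $o$. The free components of $x^i$ that meet the ball are trees determined by $\theta_i$, with probability close to one when $R$ is large. By Lemma~\ref{lem:blocks}(b), the view of a uniform element of $K_i\cup\neg K_i$ then has approximately the law $\Lambda_{\theta_i}$ on the ball. By Theorem~\ref{thm:abstract}, in the limit the $\theta_i$ are i.i.d.\ with law $\bT^R$, and independent of the weights.
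\end{proof}

\section{The limiting law of the number of solutions}\label{sec:law}

To prove Theorem~\ref{thm2}, it remains to identify $W$ in \eqref{eq:subseq}. Put
\[
f_y(u):=u^\la\one\{e^y\le u<e^{y+1}\},\qquad U_y(G):=\sum_xf_y(w(x)),
\]
where the sum is over admissible acyclic frozen configurations. In the notation of \cite{nss1,nss2}, $U_y=e^{-\la b_n}\mathbf Z^{\mathrm{tr}}_{\la,s}$ with $ns=b_n+y$. We quote the small subgraph conditioning identities of \cite{nss2}, which are outlined in Section 1.3 there, in this normalization. The constant $\kappa$ is $C_1(\la^\star,s^\star)$ from \cite[Theorem 3.22]{nss1}.

\begin{thm}[\cite{nss1,nss2}]\label{thm:ssc}
There are $\kappa>0$ and $\delta_\zeta\ge-1$, with $\sum_\zeta\mu_\zeta\delta_\zeta^2<\infty$, such that the following holds for each fixed $y$. For finitely supported nonnegative integers $(j_\zeta)$, the mixed factorial moments satisfy
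\[
\E\Big[U_y\prod_\zeta(X_\zeta)_{j_\zeta}\Big]\longrightarrow\kappa\prod_\zeta\big(\mu_\zeta(1+\delta_\zeta)\big)^{j_\zeta}.
\]
The near-independent pairs contribute $\kappa^2\exp(\sum_\zeta\mu_\zeta\delta_\zeta^2)+o(1)$ to $\E U_y^2$.
\end{thm}

Atypical configurations contribute $o(1)$ to $\E U_y$, and we discard them. By Proposition~\ref{prop:known}(d), the remaining pairs that are not near-independent contribute at most $Ce^{\la y}+o(1)$ to the second moment. The conditional variance computation of \cite{janson} therefore gives
\begin{equation}\label{eq:ssc}
\limsup_{n\to\infty}\E\big[|U_y-\Pi_l|\wedge1\big]\le C\Big(e^{\la y}+\sum_{|\zeta|>l}\mu_\zeta\delta_\zeta^2\Big)^{1/2},
\qquad\Pi_l:=\kappa\prod_{|\zeta|\le l}(1+\delta_\zeta)^{X_\zeta}e^{-\mu_\zeta\delta_\zeta}.
\end{equation}
This does not yet identify $W$, because a state may consist of several blocks, some with free cycles. We interpolate between acyclic blocks and states.

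\subsection{Parts of a state}

An \emph{$\ell$-part} is the set of solutions of $G$ that extend a given acyclic frozen configuration of $G^-$. By Lemma~\ref{lem:blocks}(b), it is the union of the blocks $B(x)$ with a given acyclic $x^-$. The $0$-parts are the acyclic blocks. By \eqref{eq:mass} and Lemma~\ref{lem:surgery}, whp each $\ell$-part whose weight exceeds a fixed positive constant lies in one state. Its configuration is then at a tight distance from a large core of that state. For $\ell$-parts $P$ and states $K$, put
\[
U^\ell_y:=\sum_Pf_y(w(P)),\qquad Q^\ell_y:=\sum_K\Big(\sum_{P\subset K}f_y(w(P))\Big)^2 .
\]

Let $s^\ell_{i,1}\ge s^\ell_{i,2}\ge\cdots$ be the ratios $|P|/|K_i|$ for the $\ell$-parts in $K_i$, and let $s_i$ collect them over all $\ell$. From now on, $n\to\infty$ along a subsequence on which the $s_i$, the $s'_i$ and the $X_\zeta$ converge jointly with the objects of Proposition~\ref{prop:limit}. In the limit, put $g^\ell_y(i):=\sum_af_y(e^{y_i}s^\ell_{i,a})$.

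\begin{lemma}\label{lem:parts}
Jointly with the other objects, $(U_y^\ell,Q_y^\ell)$ converges in law to $\big(2\sum_ig^\ell_y(i),\,2\sum_ig^\ell_y(i)^2\big)$. Moreover:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\E\sum_i|g^\ell_{-jh}(i)-f_{-jh}(e^{y_i})|$ does not depend on the integer $j$, and tends to zero as $\ell\to\infty$.
\item For fixed $\ell$ and $y$, we have $\sum_ig^\ell_{y-jh}(i)^2\to0$ in probability as $j\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The negation in Lemma~\ref{lem:flip} preserves the forcing edges of $x$, and hence preserves $x^-$. Whp it occurs far from $D(x)$, so it also preserves whether $x^-$ is acyclic. The proof of Proposition~\ref{prop:limit} therefore gives $s'_{\pi(i)}=s_i$ in the limit. Counting on both sides of $\pi$ and using \eqref{eq:balance}, we get for $F\ge0$
\begin{equation}\label{eq:shift}
\E\sum_iF(y_i+u,s_i)=e^{\la u}\,\E\sum_iF(y_i,s_i)\qquad(u=h,h').
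\end{equation}

By \eqref{eq:mass2}, the number of $\ell$-parts of weight at least $t$ is at most $\mm(t)/t$, for all $\ell$ at once. By Fatou's lemma, $\sup_\ell\sum_ig_y^\ell(i)$ is integrable. In particular, the mean measure of the weights $e^{y_i}s^\ell_{i,a}$ is locally finite on $(0,\infty)$. It has no atom, since \eqref{eq:shift} would produce a dense set of atoms of comparable mass. So the discontinuities of $f_y$ do not affect the convergence in law.

By Proposition~\ref{prop:pairs}(c) and \eqref{eq:mass}, $s^\ell_{i,1}\to1$ in probability as $\ell\to\infty$. Dominated convergence gives (a) for $j=0$. Since $f_{y-jh}(u)=e^{-\la jh}f_y(e^{jh}u)$, equation \eqref{eq:shift} shows that the expectation does not depend on $j$. In the same way,
\[
\E\sum_i\min\big(g^\ell_{y-jh}(i)^2,g^\ell_{y-jh}(i)\big)=\E\sum_i\min\big(e^{-\la jh}g_y^\ell(i)^2,g_y^\ell(i)\big)\longrightarrow0,
\]
which implies (b).
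\end{proof}

\subsection{The effect of a cycle}

Put
\[
\beta:=\bT(\text{the root edge is frozen and neutral})^k\,\big(1-(2k+2)2^{-k}\big)>0 .
\]
For a type $\zeta$ of length $l$, attach independent views with law $\bT$ to the $l$ clauses, $l$ variables and $l(k-2)$ further edges chosen in Lemma~\ref{lem:reverse}. A clause is read as the clause of the root edge, and the two edges at a variable as the first two edges at the root.

Set $\Xi_\zeta:=0$ unless all chosen clauses are slack and all chosen edges are neutral. Otherwise, fill in the free components uniformly and independently. Let $\Xi_\zeta$ be the probability, over this filling, that the $l(k-1)$ roots attached to the cycle satisfy its clauses. By the symmetry of $\bT$ under negation, the law of $\Xi_\zeta$ does not depend on the literals off the cycle. Define
\[
c_\zeta:=\beta^{-|\zeta|}\,\E\,\Xi_\zeta^\la .
\]

\begin{lemma}\label{lem:cycle}
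Fix $\ell$. As $n\to\infty$ and then $j,l\to\infty$,
\[
U^\ell_{-jh}(G)-\Pi_l(G^0)\prod_{|\zeta|\le\ell}c_\zeta^{X_\zeta}\longrightarrow0\qquad\text{in probability}.
\]
\end{lemma}

\begin{proof}
Condition on $(X_\zeta)_{|\zeta|\le\ell}$ and put $y=-jh$. Let $S$ be the sum of $f_y(w(P))$ over the $\ell$-parts whose configuration $x$ on $G^-$ satisfies $\EE(x)$. We estimate $S$ from both sides of the surgery.

First condition on $G$. By Proposition~\ref{prop:pairs}(a), each relevant event $\EE(x)$ has probability $\beta^{|A|}+o(1)$. Two of them are asymptotically independent unless their states are equal or antipodal. So $\E[(S-\beta^{|A|}U_y^\ell)^2\mid G]\le2Q_y^\ell$, up to an error tending to zero in probability. By Lemma~\ref{lem:parts}(b),
\begin{equation}\label{eq:back}
S-\beta^{|A|}U_y^\ell\longrightarrow0\qquad\text{in probability, as $n\to\infty$ and then $j\to\infty$}.
\end{equation}

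Now condition on $G^0$. The configurations counted by $S$ are exactly the acyclic frozen configurations of $G^0$ for which the chosen clauses are slack and the chosen edges are neutral. Indeed, under either description all modified clauses of $G^-$ and $G^0$ are separating and have no forcing edge. For the same reason, such an $x$ has the same extensions in $G^-$ and $G^0$. Hence
\[
S=\sum_xf_y\big(w(x)\,\Xi(x)\big),
\]
summed over the acyclic cores of $G^0$. Here $\Xi(x)$ is the fraction of $B(x)$ that satisfies the clauses $A$ of $G$, or zero if one of the conditions fails.

Set $\Xi_M(x):=\Xi(x)$ if all free trees at the chosen edges have at most $M$ variables, and $\Xi_M(x):=0$ otherwise. Since $\Xi\le1$, a term of $S$ is at most $e^{\la(y+1)}\one\{w(x)\ge e^y\}$. By typicality and \eqref{eq:mass}, replacing $\Xi$ by $\Xi_M$ changes $S$ by an amount that is small in probability for large $M$, uniformly in $j$.

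Whp the trees at distinct chosen places are distinct. Then $\Xi_M(x)$ takes finitely many values and is a function of views of bounded depth. By Proposition~\ref{prop:pairs}(a), its conditional law tends to that of $\Xi_M$, a product of independent truncated copies of the $\Xi_\zeta$, with one copy for each short cycle. Two such variables are asymptotically independent unless the states are equal or antipodal.

Up to errors tending to zero in probability, the truncated sum therefore has conditional mean
\[
\sum_{u>0}\P(\Xi_M=u)\,u^\la\,U_{y-\log u}(G^0),
\]
and conditional variance at most $C_M\sum_uQ^0_{y-\log u}(G^0)$. Both sums run over the finitely many positive values of $\Xi_M$. By Lemma~\ref{lem:reverse}, we may apply \eqref{eq:ssc} and Lemma~\ref{lem:parts}(b) to $G^0$. So the truncated sum is close to $\Pi_l(G^0)\,\E\,\Xi_M^\la$.

As $M\to\infty$, we have $\E\,\Xi_M^\la\to\beta^{|A|}\prod_{|\zeta|\le\ell}c_\zeta^{X_\zeta}$. Comparing with \eqref{eq:back} proves the lemma.
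\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
For fixed $l>\ell$, whp the surgery neither creates nor destroys a cycle with length in $(\ell,l]$. Lemmas~\ref{lem:parts} and~\ref{lem:cycle} thus give, in probability as $j\to\infty$,
\[
2\sum_ig^\ell_{-jh}(i)\longrightarrow\kappa\,T_\ell\prod_{|\zeta|\le\ell}c_\zeta^{X_\zeta}e^{-\mu_\zeta\delta_\zeta},
\qquad T_\ell:=\prod_{|\zeta|>\ell}(1+\delta_\zeta)^{X_\zeta}e^{-\mu_\zeta\delta_\zeta}.
\]
Since $\sum_\zeta\mu_\zeta\delta_\zeta^2<\infty$, we have $T_\ell\to1$ in $L^2$. By Theorem~\ref{thm:abstract}, given $W$, the sum $\sum_if_{-jh}(e^{y_i})$ has mean $\la W$ and variance $O(We^{-\la jh})$. Lemma~\ref{lem:parts}(a) now yields
\begin{equation}\label{eq:W}
W=\frac{\kappa}{2\la}\,\lim_{\ell\to\infty}\prod_{|\zeta|\le\ell}c_\zeta^{X_\zeta}e^{-\mu_\zeta\delta_\zeta}\qquad\text{in probability},
\end{equation}
where the $X_\zeta$ are independent Poisson$(\mu_\zeta)$ variables. None of the constants depends on the subsequence. Hence \eqref{eq:subseq} holds along the full sequence, and Corollary~\ref{cor:merge} completes the proof.
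\end{proof}

\appendix

\section{Local statistics}\label{app}

We prove Proposition~\ref{prop:local}. The notation and all numbered results cited in this appendix are those of \cite{nss1}.

Acyclic frozen configurations correspond bijectively to colorings $\sigma\in\Omega^E$, where $\Omega$ is countable, and
\begin{equation}\label{eq:weight}
\size(x)=\prod_v\dot\Phi(\sigma_{\delta v})\prod_a\hat\Phi^{\mathrm{lit}}\big((\sigma\oplus L)_{\delta a}\big)\prod_e\bar\Phi(\sigma_e)
\end{equation}
(Lemmas 2.8 and 2.12). A clause factor has the same value for all literals that make it nonzero (Lemma 2.15). The belief propagation fixed point $\dot q^\star$ is invariant under negation and has full support (Proposition 3.8). It defines laws $H^\star=(\dot H^\star,\hat H^\star,\bar H^\star)$ for the colors around a variable, around a clause, and on an edge (Definition 3.9). The fixed point for pairs is $\dot q^\star\otimes\dot q^\star$, and it defines $\mathbf H^\star$ in the same way (Proposition 4.8 and Definition 4.9).

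\subsection{The measures on the tree}

Consider the Markov random field on $\T$ with marginals $H^\star$. Given the colors, choose the literals of each clause uniformly among the compatible ones. Let $\bT$ be the law of the resulting view, and define $\bT_2$ from $\mathbf H^\star$ likewise. Colors encode finite free trees, so the properties of $\bT$ in Proposition~\ref{prop:local} follow from those of $\dot q^\star$.

We claim that $\bT_2=\bT\otimes\bT$. Take a finite subtree whose boundary half-edges all hang from clauses. On this subtree, the probability of $(\sigma,L)$ is proportional to the $\la$th power of \eqref{eq:weight}, times a factor $\dot q^\star(\dot\sigma_e)$ for each boundary half-edge. The probability of $(\sigma^1,\sigma^2,L)$ is proportional to the product of two such expressions. So the two colorings are independent given $L$.

The expression is preserved by negating all literals at a clause. It is also preserved by negating the literals and colors at a non-root variable, or on a boundary half-edge. These operations preserve the view and can reduce $L$ to zero. Hence the law of the view given $L$ does not depend on $L$, which proves the claim.

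\subsection{Concentration}

Give each instance $G$ with a near-independent pair of admissible acyclic configurations the mass
\[
\mathsf Q(G,x^1,x^2):=\P(G)\,\big(\size(x^1)\,\size(x^2)\big)^\la e^{-2n\la s^\star}.
\]
The total mass is $O(1)$ (Corollary 4.6, Proposition 4.15 and Lemma B.6). A pair of $t$-large cores has mass at least $\P(G)t^{2\la}/n$. So it suffices to show that \eqref{eq:indep} fails on a set of mass $o(1/n)$.

\emph{Components.} A pair splits $G$ into variables frozen in both copies, clauses separating in both copies, and \emph{union-free components}. The boundary profile $\mathbf B$ records the frequencies of the colors around the first two kinds of vertices. It uses \emph{boundary colors}, which forget the free tree behind a free edge. Let $n_{\mathfrak v}$ count the components of shape $\mathfrak v$.

By Lemma 6.8, outside mass $\exp(-c\log^2n)$ we have $\|\mathbf B-\mathbf B^\star\|_1\le n^{-0.45}$, there are at most $\log^2n$ cyclic components, and each component has at most $\log^2n$ variables. On this event, Proposition 4.7 bounds the mass of $(\mathbf B,(n_{\mathfrak v}))$ by
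\[
n^{O(1)}e^{n\Psi_\circ(\mathbf B)-2n\la s^\star}\prod_{\mathfrak v}\frac1{n_{\mathfrak v}!}\Big((e/n)^{\gamma(\mathfrak v)}J_{\mathfrak v}\mathbf w_{\mathfrak v}^{\la}\Big)^{n_{\mathfrak v}},
\]
where $\Psi_\circ$ is continuous and $\gamma=-1$ on trees. The cyclic components have polylogarithmic total size, so summing their factors gives $e^{o(n)}$.

For a tree $\mathfrak u$, let $\eta_{\mathfrak u}$ be the vector consisting of a $1$ and the counts of its boundary colors. The optimal frequencies $\mathbf p^\star_{\mathfrak u}$ satisfy
\[
J_{\mathfrak u}\mathbf w_{\mathfrak u}^\la=\mathbf p^\star_{\mathfrak u}e^{-\langle\boldsymbol\theta^\star,\eta_{\mathfrak u}\rangle},\qquad
\sum_{\mathfrak u}\mathbf p^\star_{\mathfrak u}\eta_{\mathfrak u}=\mathbf h^\star,\qquad
\Psi_\circ(\mathbf B^\star)-\langle\boldsymbol\theta^\star,\mathbf h^\star\rangle=2\la s^\star
\]
(Section 4.1, Corollary B.4 and Lemma B.6). Compatibility with $\mathbf B$ gives $\sum_{\mathfrak u}n_{\mathfrak u}\eta_{\mathfrak u}=n\mathbf h^\star+o(n)$. Therefore the mass of $(n_{\mathfrak u})$ is at most
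\[
e^{o(n)}\prod_{\mathfrak u}e^{-n\mathbf p^\star_{\mathfrak u}}\frac{(n\mathbf p^\star_{\mathfrak u})^{n_{\mathfrak u}}}{n_{\mathfrak u}!}.
\]
By the Poisson tail bound, for fixed $\mathfrak u$ and $\delta>0$, the deviation $|n_{\mathfrak u}-n\mathbf p^\star_{\mathfrak u}|>\delta n$ adds exponentially small mass.

\emph{Colors.} Consider the frequencies of the multisets of pair colors around the vertices. By Lemma B.5, if the trees occur with frequencies $\mathbf p^\star_{\mathfrak u}$, then these frequencies at the variables and clauses of the components are those of $\mathbf H^\star$. By the last paragraph, each actual frequency is at least this value, up to an arbitrarily small error. The profile $\mathbf B$ fixes the total numbers of such vertices, so the frequencies are close in $\ell^1$. It also controls the variables frozen in both copies.

By subtraction, each full color has approximately its $\mathbf H^\star$-frequency among the edges at the clauses that are separating in both copies. Permuting the variable ends among such edges of equal boundary color preserves $\mathsf Q$. So the full colors at these clauses are obtained by sampling without replacement. Under $\mathbf H^\star$ they are independent given the boundary colors, because the weight of such a clause depends only on its boundary colors. Hence, outside mass $o(1/n)$, all vertex frequencies are arbitrarily close to $\mathbf H^\star$ in $\ell^1$.

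\emph{Views.} Condition on the pair colors of all half-edges. By \eqref{eq:weight}, the matching is then uniform among those that respect the colors. The literals are independent across clauses and uniform among the compatible ones. Exploring the matching from a uniform site shows that the mean of $\nu^R[x^1,x^2]$ is close to $\bT_2^R=\bT^R\otimes\bT^R$. A transposition in the matching, or a change of the literals at one clause, moves $\nu^R[x^1,x^2]$ by $O(1/n)$. The Azuma--Hoeffding inequality now gives \eqref{eq:indep}, outside exponentially small additional mass.

For a single configuration, use the mass $\P(G)\size(x)^\la e^{-n\la s^\star}$, for which an error $o(n^{-1/2})$ suffices. Lemma 6.3 controls the boundary profile outside mass $O(n^{-1}\log^3n)$. The same three steps then apply, with Proposition 3.7 and Lemmas B.1 and B.2 in place of their pair versions. \qed

\end{document}
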